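\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}
\newcommand{\qi}{\mathbf i}\newcommand{\qj}{\mathbf j}\newcommand{\qk}{\mathbf k}
\newcommand{\cE}{\mathcal E}\newcommand{\cU}{\mathcal U}\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Convergence of spherical Fourier sums using the\\ quaternionic Monge--Amp\`ere equation}
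\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that in every dimension, the spherical partial sums of a Fourier series or Fourier integral converge almost everywhere whenever $|\hat f(\xi)|^2(\log\log|\xi|)^8$ is summable at infinity. The classical sufficient condition, from the Rademacher--Menshov theorem, has $(\log|\xi|)^2$ in place of $(\log\log|\xi|)^8$. The main ingredient is a Kakeya-type theorem with only logarithmic losses: a wave can concentrate on a measurable set $F$ only through wave packets that stay inside a set not much larger than $F$. We prove this by combining the quaternionic Monge--Amp\`ere equation with an exact identity for the Schr\"odinger flow. A bisection argument over scales then gives a maximal inequality for spherical sums.
\end{abstract}

\section{Introduction}
The spherical partial sums of $f\in L^2(\TT^n)$, where $\TT=\RR/2\pi\ZZ$, are
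\[
S_Rf(x)=\sum_{|\xi|\le R}\hat f(\xi)e^{ix\cdot\xi}.
\]
For $f\in L^2(\RR^n)$ the same symbol denotes the corresponding Fourier integral. The Kakeya problem entered Fourier analysis through these operators: Fefferman \cite{F1} used Besicovitch sets to show that when $n\ge2$ they are uniformly bounded on $L^p$ only for $p=2$. At that exponent the basic question is pointwise convergence.

\begin{conj}[Lusin's problem for spherical sums]\label{lusin}
If $f\in L^2(\TT^n)$ or $f\in L^2(\RR^n)$, then $S_Rf\to f$ almost everywhere as $R\to\infty$.
\end{conj}

For $n=1$ this is Carleson's theorem \cite{Ca}. It is open for every $n\ge2$. Partial results are stated in terms of \emph{Weyl multipliers}, which are weights $w$ such that convergence holds whenever $|\hat f|^2w$ is summable. The Rademacher--Menshov theorem \cite{KS} uses nothing but orthogonality, and it shows that $(\log|\xi|)^2$ is a Weyl multiplier. For Fourier integrals this result is due to Carbery and Soria \cite{CS}; see also \cite{MMP}. As far as we know, the exponent $2$ has not been lowered in any dimension $n\geq 2$. We remove every power of the logarithm.

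\begin{thm}[Convergence of spherical sums]\label{main}
Let $n\ge2$ and $w(\xi)=(\log\log(100+|\xi|))^8$. For all $f\in L^2(\TT^n)$ and $\lambda>0$,
\begin{equation}\label{mainineq}
\Big|\Big\{x\in\TT^n:\sup_{R>0}|S_Rf(x)|>\lambda\Big\}\Big|\le \frac{C(n)}{\lambda^2}\sum_{\xi\in\ZZ^n}|\hat f(\xi)|^2w(\xi).
\end{equation}
The same holds for $f\in L^2(\RR^n)$, with $x$ restricted to any unit ball and the sum replaced by an integral. In both cases $S_Rf\to f$ almost everywhere if the right side is finite.
\end{thm}

In particular, $\sup_{R\le N}|S_Rf|$ has weak $L^2(\TT^n)$ norm $O((\log\log N)^4\|f\|_2)$. The table compares the Weyl multipliers.
\begin{center}
\begin{tabular}{c|c|l}
$n$ & $w$ & \\ \hline
$1$ & $\log|\xi|$ & Kolmogorov--Seliverstov, Plessner\\
$1$ & $1$ & Carleson \cite{Ca}\\
$\ge2$ & $(\log|\xi|)^2$ & Rademacher--Menshov, Carbery--Soria \cite{CS}\\
$\ge2$ & $(\log\log|\xi|)^8$ & Theorem \ref{main}
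\end{tabular}
\end{center}

Theorem \ref{main} follows from an estimate on a single annulus. Fix a smooth nondecreasing function $\Phi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$, and that obeys the Gevrey bounds $|\Phi^{(j)}|\le C^{j+1}(j!)^2$. With $A=-\Delta/2$, put
\begin{equation}\label{defS}
S_{\tau,k}=\Phi(2^k(\tau-A)).
\end{equation}
This is a ball multiplier whose edge has been smoothed at scale $2^{-k}$. We call $k$ the \emph{level}.

\begin{thm}[Maximal estimate on one annulus]\label{annulus}
For all sufficiently large integers $K$ and all $f\in L^2(\RR^n)$,
\[
\Big\|\sup_{100\le\tau\le400}|S_{\tau,K}f|\Big\|_{L^{2,\infty}(\RR^n)}\le C(n)(\log K)^4\|f\|_2 .
\]
\end{thm}

Adding the $K$ levels by the triangle inequality gives the bound $O(K)$, which is the Rademacher--Menshov bound. To do better we split the levels into a coarse half and a fine half. Near a typical point the fine half involves only $K^{O(1)}$ radii, and on so few radii the coarse half has norm $O(\log^3K)$. The two halves are therefore almost orthogonal, and we repeat the argument inside each of them. The bisection is carried out in Section \ref{bisec}, and the two theorems are proved in Section \ref{final}.

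\begin{rem}
We do not prove Conjecture \ref{lusin}. Both the bisection and the count of radii lose powers of $\log K$.
\end{rem}

\subsection{Waves inside measurable sets}
The count of radii comes from a Kakeya-type theorem. For $h>0$ let $\cU_\sigma=e^{-i\sigma h\Delta/2}$, where $\im\sigma\ge0$. For $(a,v)\in\RR^{2n}$ put
\[
\phi_{a,v}(x)=(\pi h)^{-n/4}e^{-|x-a|^2/2h-iv\cdot x/h},\qquad
\ell_{a,v}=\{a+tv:-1\le t\le1\},\qquad d\mu=\frac{da\,dv}{(2\pi h)^n}.
\]
The packet $\cU_t\phi_{a,v}$ travels along the segment $\ell_{a,v}$, and every $u\in L^2$ satisfies $u=\int\langle u,\phi_{a,v}\rangle\phi_{a,v}\,d\mu$.

\begin{thm}[Waves inside measurable sets]\label{waves}
Let $K$ be large, let $4^{-K}\le h\le K^{-3}$, and let $r=Kh^{1/2}$. For each $F\subset\RR^n$ of finite measure there is an open set $F^*$ with
\[
|N_{2r}(F^*)|\le K^{C(n)}|F|
\]
that has the following property. Suppose $c\in L^2(\mu)$ is supported on pairs with $|v|\le50$ and $\ell_{a,v}\not\subset F^*$, and let $u=\int c(a,v)\phi_{a,v}\,d\mu$. Then
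\begin{equation}\label{wavesineq}
\int_{-1}^1\int_F|\cU_{t+ih}u|^2\,dx\,dt\le C(n)K^{-7}\|c\|_{L^2(\mu)}^2 .
\end{equation}
\end{thm}

Informally, $F^*$ must contain every tube that spends much of its length in $F$. Thus Theorem \ref{waves} is a relative of Zahl's lemma \cite{Z} that extending the $\delta$-tubes inside a semi-algebraic set increases volume by at most $\delta^{-\varepsilon}$. That lemma led to Kakeya maximal estimates at dimension about $(2-\sqrt2)n$, which were also found by Hickman, Rogers, and Zhang \cite{HRZ}. The Kakeya set conjecture has since been proved in $\RR^3$ by Wang and Zahl \cite{WZ}; see \cite{OA} for the maximal conjecture in $\RR^3$ and the set conjecture in $\RR^4$. Our application needs arbitrary sets, it needs waves in place of tubes, and it cannot afford a loss of $\delta^{-\varepsilon}$. In the plane, estimates with logarithmic losses go back to C\'ordoba \cite{Co}. Related weighted estimates with $\delta^{-\varepsilon}$ losses are in \cite{CIW}.

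We prove Theorem \ref{waves} in Section \ref{wavesec}. We place $\RR^n$ inside the quaternionic space $\HH^n$ and attach to $F$ a potential that is superharmonic on all quaternionic lines. This potential plays the part of the auxiliary polynomial in the arguments of Dvir \cite{Dv} and Arsovski \cite{Ar}. Its level sets are controlled by a capacity argument in the style of Bedford and Taylor \cite{BT}.

\subsection{Notation}
The notation $X\lesssim Y$, or $X=O(Y)$, allows a constant depending on $n$ and $\Phi$. The letters $C$ and $c_0$ denote large and small constants of this kind, which may change from line to line. The integer $K$ is large in terms of these constants, and from now on $N=2^K$. We write $N_r(X)$ for the $r$-neighborhood of $X$, and $\|\cdot\|$ for $L^2$ norms and $L^2$ operator norms. If $J$ is an interval, $sJ$ is its concentric dilate.

\section{A Kakeya-type theorem for waves}\label{wavesec}
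Throughout this section $K,h,r$ are as in Theorem \ref{waves}.

\subsection{Tools from quaternionic potential theory}
Sums over $e$ run over the units $1,\qi,\qj,\qk$ of $\HH$, and we identify $\CC$ with $\RR+\RR\qi$. For a real $C^2$ function $g$ on a domain in $\HH^n$ and a vector $b\in\HH^n$, let
\[
\Delta_bg(q)=\sum_e\frac{d^2}{ds^2}\Big|_{s=0}g(q+sbe).
\]
This is the Laplacian of $g$ along the line $q+b\HH$. The function $g$ is \emph{plurisubharmonic} (psh) if $\Delta_bg\ge0$ for all $b$. Equivalently, the hyperhermitian matrix $(\partial^2g/\partial\bar q_l\partial q_m)$ is nonnegative \cite{Al1}. The diagonal entries of this matrix are the Laplacians in the separate variables $q_l$. Its Moore determinant, the product of its eigenvalues, is denoted $\MA(g)$. Hence
\begin{equation}\label{amgm}
\Delta g\ge n\MA(g)^{1/n}\qquad\text{if $g$ is psh.}
\end{equation}
We need Alesker's solution of the Dirichlet problem \cite{Al2} (see also \cite{Zhu}) and the comparison principle \cite{WaZ}. Let $\Omega\subset\HH^n$ be a Euclidean ball.

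\begin{thm}\label{dirichlet}
If $\kappa\in C^\infty(\overline\Omega)$ is positive, there is a psh function $g\in C^\infty(\overline\Omega)$ with $\MA(g)=\kappa$ in $\Omega$ and $g=0$ on $\partial\Omega$.
\end{thm}

\begin{thm}\label{comparison}
If $g_1,g_2\in C^\infty(\overline\Omega)$ are psh and $g_1\ge g_2$ on $\partial\Omega$, then
$\int_{\{g_1<g_2\}}\MA(g_2)\le\int_{\{g_1<g_2\}}\MA(g_1)$.
\end{thm}

Let $\EE=\RR+\RR\qi+\RR\qj$. We write points of $\HH^n$ as $z+w\qk$ with $z\in\EE^n$, and
\[
z=x+Y,\qquad Y=y\qi+y'\qj,\qquad x,y,y',w\in\RR^n .
\]
A function on $\EE^n$ is also regarded as a function on $\HH^n$ that does not depend on $w$.

\subsection{Majorants of measurable sets}
\begin{lem}\label{majorant}
Let $E\subset\RR^n$ be a finite union of cubes of the grid $h\ZZ^n$, and let $0<\lambda<1$. There are $V\in C_c^\infty(\EE^n)$, a measurable function $W$ on $\EE^n$, and an open set $F^*\subset\RR^n$ with these properties.
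\begin{enumerate}
\item[V1.] $0\le V\le W\lesssim1$, $W$ is supported where $|Y|\lesssim1$, and $V\gtrsim1$ on the $h$-neighborhood of $E$ in $\EE^n$.
\item[V2.] $\Delta_bV\le C|b|^2W$ for all $b\in\HH^n$.
\item[V3.] $|N_{2r}(F^*)|\lesssim K^n\lambda^{-2n-1}|E|$.
\item[V4.] If $|v|\le50$ and $\ell_{a,v}\not\subset F^*$, then
\[
r^{-3n}\int_{t\in\EE,\,|t|\le4}\ \int_{z\in\EE^n,\,|z|\le r}W(a+vt+z)\,dz\,dt\lesssim\lambda .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Group the cubes of $E$ according to the unit lattice cube containing their centers. We construct $V,W,F^*$ for each nonempty group, and then add the functions and take the union of the sets. The functions belonging to a group will be supported within distance $O(1)$ of it, so only $O(1)$ groups affect any point or any integral in V4. We may therefore assume that $E\subset B(0,n)$ is nonempty.

Let $D=2000n$, $\Omega=B(0,D)\subset\HH^n$, and $\Sigma=\{x+w\qk:x\in E,\ |w|\le1\}$. Since $|N_{3h}(\Sigma)|\lesssim h^{2n}|E|$, there is a smooth $\kappa>0$ with $\kappa\ge h^{-2n}$ on $N_{2h}(\Sigma)$ and $\int_\Omega\kappa\lesssim|E|$. Let $-g$ be the solution given by Theorem \ref{dirichlet}. Then $g>0$ in $\Omega$. By \eqref{amgm}, $-\Delta g\ge h^{-2}$ on $N_{2h}(\Sigma)$. The maximum principle on balls of radius $h$ gives
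\begin{equation}\label{glarge}
g\gtrsim1\quad\text{on }N_h(\Sigma).
\end{equation}

Next we bound the level sets of $g$. The function $\psi=\sum_l\log(|Y_l|^2+r^2)$ is psh, its oscillation on $\Omega$ is $O(K)$, and
\[
\MA(\psi)=\prod_l\frac{4r^2}{(|Y_l|^2+r^2)^2}\gtrsim r^{-2n}\quad\text{if }|Y|\le3r.
\]
Given $\theta>0$, apply Theorem \ref{comparison} with $g_1=-g$ and $g_2=\theta(\psi-\max\psi)/\operatorname{osc}\psi$. Since $-\theta\le g_2\le0$, we get
\begin{equation}\label{level}
|\{g>\theta,\ |Y|\le3r\}|\lesssim r^{2n}(K/\theta)^n|E| .
\end{equation}

Put $\Gamma=(g/(1+g))^{1/2}$. On each quaternionic line $\Gamma^2$ is superharmonic, so $\Gamma\Delta_b\Gamma\le-|\nabla_b\Gamma|^2$, where $\nabla_b$ is the gradient along the line. In particular $\Gamma$ is superharmonic on lines. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,2n)$, and supported in $B(0,3n)$. Then
\[
\Delta_b(\chi^2\Gamma)\le-\chi^2\frac{|\nabla_b\Gamma|^2}{\Gamma}+4\chi|\nabla_b\chi||\nabla_b\Gamma|+\Gamma\Delta_b(\chi^2)\le C|b|^2\,\Gamma1_{B(0,3n)} .
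\]
Define
\[
V(z)=\int(\chi^2\Gamma)(z+w\qk)\,dw,\qquad W(z)=\int(\Gamma1_{B(0,3n)})(z+w\qk)\,dw .
\]
The last inequality gives V2, and \eqref{glarge} gives V1.

Let $F^*$ be the set of $x\in\RR^n$ with $|x|<D/4$ and
\begin{equation}\label{defFstar}
r^{-3n}\int_{|z|\le r}\int_{|w|\le D/4}\Gamma(x+z+w\qk)\,dw\,dz>\lambda .
\end{equation}
Recall that $\Gamma\le\min(1,g^{1/2})$. If $x\in N_{2r}(F^*)$, then $\{g>c_0\lambda^2\}$ therefore meets the cylinder $\{|z-x|\le3r\}$ in measure $\gtrsim\lambda r^{3n}$. Integrating in $x$ and using \eqref{level},
\[
\lambda r^{3n}|N_{2r}(F^*)|\lesssim r^n\cdot r^{2n}(K/\lambda^2)^n|E|.
\]
This is V3.

For V4, choose $x_0\in\ell_{a,v}\setminus F^*$. We may assume $|x_0|<D/4$, as otherwise the integral vanishes. Write $a+vt=x_0+vt'$ with $t'\in\EE$, $|t'|\le5$. If $q=t'+s\qk$ with $|s|\le1$, then
\[
W(x_0+vt'+z)\le\int_{|w|\le D/4}\Gamma(x_0+z+w\qk+vq)\,dw,
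\]
because $vs\qk$ merely translates $w$. Integrate in $q$, and enlarge the range to $|q|\le6$. All points involved lie in $\Omega$, and the integrand on the right is superharmonic in $q$. Its integral over $|q|\le6$ is thus at most a constant times its value at $q=0$. Since \eqref{defFstar} fails at $x_0$, V4 follows.
\end{proof}

\subsection{An identity for the Schr\"odinger flow}
A single segment extends to a quaternionic line. We now find a substitute for this extension that applies to an arbitrary wave.

Let $0\ne u\in L^2(\RR^n)$. For $\im\sigma>0$ the function $\cU_\sigma u$ extends to an entire function $\tilde u(\sigma,\zeta)$ of $\zeta\in\CC^n$, which is also holomorphic in $\sigma$. Write $t\in\EE\setminus\RR$ as $t=t_0+s\omega$, where $t_0\in\RR$, $s>0$, and $\omega$ is a unit vector in $\RR\qi+\RR\qj$. For $z=x+Y\in\EE^n$ put $\sigma=t_0+is$ and $\zeta=x+i\,Y\!\cdot\omega$, and define
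\begin{equation}\label{defrho}
\rho[u](t,z)=(\pi hs)^{-n}e^{-|Y|^2/hs}\,|\tilde u(\sigma,\zeta)|^2 .
\end{equation}
Plancherel's theorem in $x$ and a Gaussian integral in $Y$ give
\begin{equation}\label{mass}
\int\rho[u]\,dz=\|u\|^2,\qquad\int\frac{|Y|^2}{s^2}\rho[u]\,dz=\|h\nabla u\|^2+\frac{nh}{s}\|u\|^2 .
\end{equation}
Where $\tilde u\ne0$, write $ih\,\partial_\zeta\tilde u/\tilde u=p_1+ip_2$ with $p_1,p_2\in\RR^n$, and define vectors in $\HH^n$ by
\[
p=p_1+p_2\omega,\qquad\alpha=Y(s\omega)^{-1},\qquad b=\tfrac12(\alpha+p).
\]
Note that
\begin{equation}\label{bsize}
|b|^2\rho[u]\le\frac{|Y|^2}{s^2}\rho[u]+\sum_l\rho[h\partial_lu].
\end{equation}

\begin{lem}\label{identity}
For $V\in C_c^\infty(\EE^n)$ and $t\in\EE\setminus\RR$,
\[
\Delta_t\int V(z)\rho[u](t,z)\,dz=\int\Delta_{b(t,z)}V(z)\,\rho[u](t,z)\,dz .
\]
\end{lem}

\begin{proof}
Dilating $z$, we may take $h=1$. Write $\rho=\rho[u]$, and regard all functions as functions on $\HH\times\HH^n$ that do not depend on the $\qk$-components. Let $\partial_e$ be the derivative in $t$ in direction $e$. Let $\nabla$ and $\dv$ act in the second variable, and put $D_e=\partial_e+be\cdot\nabla$. We claim that where $\rho\neq0$,
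\begin{equation}\label{euler}
\partial_e\rho+\dv(\rho\,be)=0\quad\text{for every }e,\qquad\qquad\sum_e(D_eb)e=0 .
\end{equation}
Rotations of the plane $\RR\qi+\RR\qj$ that fix $1$ and $\qk$ are automorphisms of $\HH$. The first equation is linear in $e$, and the second does not depend on the choice of orthonormal basis. So it suffices to check \eqref{euler} at a point where $\omega=\qi$.

At such a point $\alpha=(y+y'\qk)/s$. With $\beta=y/s+p_1$ and $\gamma=y'/s$,
\[
2b=\beta+p_2\qi+\gamma\qk,\quad 2b\qi=-p_2+\beta\qi+\gamma\qj,\quad 2b\qj=-\gamma\qi+\beta\qj+p_2\qk,\quad 2b\qk=-\gamma-p_2\qj+\beta\qk .
\]
Also $\frac12\nabla\log\rho=p_2+(p_1-y/s)\qi-\gamma\qj$. Let $P=\partial_\zeta(p_1+ip_2)$ and $T=\operatorname{tr}P$. The equation $\partial_\sigma\tilde u=-\frac i2\Delta_\zeta\tilde u$ says that $2\partial_\sigma\log\tilde u=-T+i\sum_lp_l^2$, where here $p_l$ runs over the $n$ complex coordinates of $p$. Moreover $\partial_\qj\omega=\qj/s$ and $\partial_\qj\zeta=i\gamma$. Using the Cauchy--Riemann equations for the last column, we obtain
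\[
\begin{array}{c|c|c|c}
e&\partial_e\log\rho&be\cdot\nabla\log\rho&\dv(be)\\ \hline
1&-\re T-2p_1\cdot p_2&2p_1\cdot p_2&\re T\\
\qi&\im T-|p_1|^2+|p_2|^2-\frac ns+\frac{|Y|^2}{s^2}&|p_1|^2-|p_2|^2-\frac{|Y|^2}{s^2}&-\im T+\frac ns\\
\qj&2p_1\cdot\gamma&-2p_1\cdot\gamma&0\\
\qk&0&0&0
\end{array}
\]
where $p_1,p_2$ are again the real and imaginary parts of $p$. Each row sums to zero, which is the first equation in \eqref{euler}.

For the second, note that $D_e\alpha=(D_eY-\alpha D_e(s\omega))(-\qi/s)$. Here $D_eY$ and $D_e(s\omega)$ are the $(\qi,\qj)$-parts of $be$ and $e$. Thus the first factor is $\frac12(p_1-\alpha)e$ for $e\in\{\qi,\qj\}$ and $\frac12p_2\qi e$ for $e\in\{1,\qk\}$. Since $\qi\qi\qi+\qj\qi\qj=0$ and $\qi+\qk\qi\qk=2\qi$,
\[
\sum_e(D_e\alpha)e=p_2/s .
\]
Next, $D_ep=(\partial_\sigma p)D_e\sigma+PD_e\zeta+p_2D_e\omega$. We have $D_\qi\sigma=iD_1\sigma$ and $D_\qi\zeta=iD_1\zeta$, so the terms $e=1$ and $e=\qi$ of $\sum_e(D_ep)e$ cancel. We also have $D_\qj\sigma=D_\qk\sigma=0$, $D_\qj\zeta=i\gamma/2$, and $D_\qk\zeta=-\gamma/2$. Hence
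\[
\sum_e(D_ep)e=\tfrac12P\gamma\,(\qi\qj-\qk)+p_2\qj\qj/s=-p_2/s .
\]
This proves \eqref{euler}.

The first equation in \eqref{euler} gives $\partial_e(\rho\,be)=\rho(D_eb)e-\dv(\rho\,be\otimes be)$. Take the divergence, sum over $e$, and use both equations. The result is
\begin{equation}\label{divdiv}
\Delta_t\rho=\dv\dv\Big(\rho\sum_ebe\otimes be\Big).
\end{equation}
The tensor in parentheses extends smoothly across the zeros of $\tilde u$. Indeed, $\rho p$ is smooth. The expression $\sum_epe\otimes pe$ is unchanged when $p$ is multiplied on the right by a unit quaternion, so multiplying it by $|\tilde u|^2$ has the same effect as replacing $p_1+ip_2$ by $i\partial_\zeta\tilde u$. The zero set has empty interior, so \eqref{divdiv} holds everywhere. Now integrate against $V$.
\end{proof}

\subsection{Proof of Theorem \ref{waves}}
Normalize $\|c\|_{L^2(\mu)}=1$. Since $h\nabla\phi_{a,v}=-(iv+x-a)\phi_{a,v}$, the Plancherel identity for the short-time Fourier transform gives $\|u\|+\|h\nabla u\|\lesssim1$.

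Let $E$ be the union of the $h$-cubes in which $F$ has density at least $K^{-7}$, so that $|E|\le K^7|F|$. Apply Lemma \ref{majorant} with $\lambda=K^{-11n-16}$. The measure bound for $F^*$ is V3. Put $\rho=\rho[u]$ and
\[
\mathcal I(t)=\int V\rho\,dz,\qquad\mathcal J(t)=\int W(1+|b|^2)\rho\,dz,\qquad
\Theta=\int_{|t_0|\le2,\ h\le s\le3}\mathcal J(t)\,dt .
\]

\noindent\textbf{Step 1: passing to $\rho$.}
Let $s=h$. For each $h$-cube $q$, the sub-mean value inequality for $|\tilde u|^2$ gives
\[
\sup_q|\cU_{t_0+ih}u|^2\lesssim h^{-n}\int_{N_h(q)}\rho(t,z)\,dz,
\]
where the neighborhood is taken in $\EE^n$. Multiply by $|F\cap q|$ and sum over $q$. By \eqref{mass} and V1,
\begin{equation}\label{step1}
\int_F|\cU_{t_0+ih}u|^2\lesssim K^{-7}+\mathcal I(t_0+h\omega)\quad\text{for every }\omega.
\end{equation}

\noindent\textbf{Step 2: moving away from the real axis.}
By Lemma \ref{identity}, V1, and V2, we have $0\le\mathcal I\le\mathcal J$ and $\Delta\mathcal I\le C\mathcal J$. Let $\chi$ be a cutoff supported in $(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\varphi(s)=\iint\chi(t_0)\mathcal I(t_0+s\omega)\,dt_0\,d\omega$. In cylindrical coordinates, two integrations by parts in $t_0$ give
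\[
(s\varphi')'\le Cs\iint_{|t_0|\le2}\mathcal J\,dt_0\,d\omega.
\]
There is $s_1\in[1,2]$ with $\varphi(s_1)\le\Theta$. As $\varphi\ge0$, there is $s_2\in[s_1,3]$ with $-\varphi'(s_2)\le\Theta$. Integrating from $s$ to $s_2$ gives $-s\varphi'(s)\le C\Theta$ for $h\le s\le s_1$. Therefore
\begin{equation}\label{step2}
\varphi(h)\lesssim\Theta\log(1/h)\lesssim K\Theta .
\end{equation}
By \eqref{step1} and \eqref{step2}, it remains to prove $\Theta\lesssim K^{-8}$.

\medskip\noindent\textbf{Step 3: following the packets.}
By \eqref{mass} and \eqref{bsize}, $\mathcal J\lesssim1$ when $s\ge h$. So the region $s\le K^{-4}$ contributes $O(K^{-8})$ to $\Theta$. For the rest we use the formula
\[
\tilde\phi_{a,v}(\sigma,\zeta)=(\pi h)^{-n/4}(1-i\sigma)^{-n/2}\exp\Big(-\frac{(\zeta-a-\sigma v)^2}{2h(1-i\sigma)}-\frac{iv\cdot\zeta}h+\frac{i\sigma|v|^2}{2h}\Big).
\]
It shows that $\rho[\phi_{a,v}](t,z)=\rho[\phi_{0,0}](t,z-a-vt)$. For $\omega=\qi$, the exponent in $\rho[\phi_{0,0}]$ is $-1/h$ times
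\[
\frac{|(1+s)x-t_0y|^2}{(1+s)|1-i\sigma|^2}+\frac{|y|^2}{s(1+s)}+\frac{|y'|^2}s,
\]
which is $\gtrsim|z|^2$ for $|t|\le4$. Hence, for $|v|\le50$,
\begin{equation}\label{packet}
\rho[\phi_{a,v}]+\sum_l\rho[h\partial_l\phi_{a,v}]\lesssim s^{-n}h^{-3n/2}e^{-2c_0|z-a-vt|^2/h}.
\end{equation}
The quantity $\rho[u]^{1/2}$ is sublinear in $u$, and $\int e^{-c_0|z-a-vt|^2/h}\,d\mu\lesssim s^{-n}$. By Cauchy--Schwarz and \eqref{bsize}, on the support of $W$,
\[
(1+|b|^2)\rho\lesssim s^{-2n-2}\int|c(a,v)|^2\,h^{-3n/2}e^{-c_0|z-a-vt|^2/h}\,d\mu .
\]
The Gaussian $h^{-3n/2}e^{-c_0|z|^2/h}$ is at most $K^{3n}r^{-3n}$, and its integral over $|z|>r$ is $O(\lambda)$. By V4, the region $s\ge K^{-4}$ contributes $O(K^{8n+8}K^{3n}\lambda)=O(K^{-8})$ to $\Theta$. \qed

\section{A bisection of the levels}\label{bisec}
This section reduces a maximal estimate to two statements: a localization property, and an estimate in which only a few radii occur. Discarding pieces of low density and points of high overlap is an idea from Fefferman's proof of Carleson's theorem \cite{F2}. We need the reduction in two settings:
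\begin{enumerate}
\item[(I)] On $\RR$, with $A=-i\,d/dx$ and $U(t)=e^{itA}$. Here $\cQ_l$ is a tiling by intervals of length $2^l$.
\item[(II)] On $\RR^n$, with $A=-\Delta/2$ and $U(t)=e^{(it-1)A}$. Here $\cQ_l$ is a tiling by cubes of side $2^{l/2}$.
\end{enumerate}
In both, $S_{\tau,k}$ is given by \eqref{defS} and $S_{-\infty,k}=0$. The \emph{spectrum} of a function refers to $A$.

We begin with two elementary bounds. Suppose $\eta$ is supported in an interval of length $O(2^{-k})$ inside $[0,800]$, and $|\eta^{(j)}|\le C^{j+1}(j!)^22^{kj}$. The same is then true of $\eta(\lambda)e^\lambda$. Integration by parts bounds the Fourier transforms of both functions by a constant times $\omega_k(t)=2^{-k}\exp(-c_0|2^{-k}t|^{1/2})$. By Fourier inversion and Cauchy--Schwarz,
\begin{equation}\label{pointwise}
|\eta(A)u|^2\lesssim\cE_ku:=\int|U(t)u|^2\omega_k(t)\,dt .
\end{equation}
All such multipliers below have uniform constants, and we fix $\omega_k$ accordingly. Note that $\int\cE_ku\lesssim\|u\|^2$ and
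\begin{equation}\label{tail}
\int_{|t|>K^32^k}\omega_k\le N^{-20}.
\end{equation}

For a function $g$ on an interval $I$, set $g(-\infty)=0$ and $\sigma_0=-\infty$, and let
\[
\Var_m(g)=\sup_{\sigma_1\le\dots\le\sigma_m\text{ in }I}\Big(\sum_{i=1}^m|g(\sigma_i)-g(\sigma_{i-1})|^2\Big)^{1/2}.
\]
If $|I|\ge1/R$ then, uniformly in $m$,
\begin{equation}\label{sobolev}
\Var_m(g)^2\lesssim\int_I\big(R|g|^2+R^{-1}|g'|^2\big).
\end{equation}
For increments of length at most $1/R$ this is Cauchy--Schwarz. An interval of length $1/R$ contains $O(1)$ endpoints of longer increments, and we bound $|g|^2$ at each of them by Sobolev's inequality.

Given measurable functions $\sigma_1\le\dots\le\sigma_m$ of $x$ with values in $\{-\infty\}\cup[80,420]$, define the vector-valued operator
\[
X^\sigma_lf(x)=\big(S_{\sigma_i(x),l}f(x)-S_{\sigma_{i-1}(x),l}f(x)\big)_{i=1}^m .
\]

\begin{defn}\label{defL}
Suppose each $Q\in\cQ_l$ is assigned a set $\Lambda_Q\subset[80,420]$ that is a union of at most $M$ closed intervals of length $2^{-l}$. Let $Z^\sigma$ be the projection that keeps the $i$-th component at $x\in Q$ if $\sigma_i(x)$ or $\sigma_{i-1}(x)$ lies in $\Lambda_Q$, and deletes it otherwise. We let $L(m,M)$ be the least number $L\ge1$ with $\|Z^\sigma X_l^\sigma\|\le L$ for all $0\le l\le K$ and all choices of $\sigma$ and $\{\Lambda_Q\}$.
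\end{defn}

\begin{defn}
A \emph{localizer} for a set $F$ at level $k$ is a self-adjoint contraction $\Pi$ together with a set $\hat F$ such that
\begin{align}
\int_F\cE_k((1-\Pi)u)&\lesssim K^{-4}\|u\|^2&&\text{if $u$ has spectrum in }[0,800],\label{loc1}\\
\int_{\hat F^c}\cE_k(\Pi u)&\lesssim N^{-20}\|u\|^2&&\text{for all }u.\label{loc2}
\end{align}
\end{defn}

Below, $J$ ranges over dyadic intervals of length $2^{-k}$, $1\le k\le K$, for which $2J$ meets $[100,400]$. We call $k$ the level of $J$. There are $O(N)$ such intervals.

\begin{prop}\label{bisection}
Let $m\le N$, and let $\tau_1\le\dots\le\tau_m$ be measurable functions from a set $G$ to $[100,400]$. Suppose that each set
\[
F_J=\{x\in G:\tau_i(x)\in2J\text{ for some }i\}
\]
has a localizer $(\Pi_J,\hat F_J)$ at the level of $J$. Let $G'\subset G$. Suppose that for each $l$, every $Q\in\cQ_l$ that meets $G'$ meets $\hat F_J$ for at most $M$ intervals $J$ of level greater than $l$. Then
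\[
\|1_{G'}X_k^\tau\|\lesssim L(m,21M)\log K\qquad(0\le k\le K).
\]
\end{prop}

\begin{proof}
Put $\tau_i=-\infty$ off $G$. Write $L=L(m,21M)$, $X_k=1_{G'}X_k^\tau$, and $T_k=X_k-X_{k-1}$.

\medskip\noindent\textbf{Step 1: single levels.}
Fix $k\geq 1$, and let $J$ run over intervals of level $k$. Take a partition of unity $\{\chi_J\}$ on $[100,400]$ with $\chi_J$ supported in $2J$ and $|\chi_J'|\lesssim2^k$. Let $P_J$ be a Gevrey function of $A$ that equals $1$ on $7J$ and is supported in $8J$. For a family $\mathbf u=(u_J)$ define
\[
g_x(\tau)=\sum_J\chi_J(\tau)(S_{\tau,k}-S_{\tau,k-1})u_J(x),\qquad B_k\mathbf u(x)=1_{G'}(x)\big(g_x(\tau_i(x))-g_x(\tau_{i-1}(x))\big)_{i=1}^m .
\]
Then $T_kf=B_k((P_Jf)_J)$. Only those $J$ with $x\in F_J$ affect $B_k\mathbf u(x)$, so \eqref{sobolev} and \eqref{pointwise} give
\begin{equation}\label{Bbound}
|B_k\mathbf u|^2\lesssim\sum_J1_{F_J}\cE_ku_J .
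\end{equation}
Hence $\|B_k\|+\|T_k\|\lesssim1$. Also $\|X_0\|\lesssim1$ by \eqref{sobolev}, so $\|X_k\|\lesssim K$. Define $\tilde T_kf=B_k((\Pi_JP_Jf)_J)$. By \eqref{Bbound} and \eqref{loc1},
\begin{equation}\label{Terror}
\|T_k-\tilde T_k\|\lesssim K^{-2}.
\end{equation}

\noindent\textbf{Step 2: almost orthogonality.}
Let $l\le k'<k''\le K$ and $Y=X_{k''}-X_{k'}$. We claim that
\begin{equation}\label{cross}
\|X_l^*Y\|+\|X_lY^*\|\lesssim L(\|Y\|+1).
\end{equation}
Let $\tilde Y=\sum_{k'<k\le k''}\tilde T_k$. By \eqref{Terror}, $\|Y-\tilde Y\|\lesssim K^{-1}$. As $\|X_l\|\lesssim K$, it suffices to prove \eqref{cross} for $\tilde Y$.

Let $Q\in\cQ_l$ meet $G'$. Call an interval $J$ of level greater than $l$ \emph{present} on $Q$ if $\hat F_J$ meets $Q$, and \emph{absent} otherwise. Let $\Lambda_Q$ be the closed $10\cdot2^{-l}$-neighborhood of the union of the present intervals. It is a union of at most $21M$ intervals of length $2^{-l}$. For the other $Q$ put $\Lambda_Q=\emptyset$.

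A component of $\tilde T_kf(x)$ that is deleted by $Z^\tau$ involves only absent intervals $J$. The proof of \eqref{Bbound} therefore gives
\[
|(1-Z^\tau)\tilde T_kf|^2\lesssim\sum_J1_{\hat F_J^c}\cE_k(\Pi_JP_Jf).
\]
By \eqref{loc2}, $\|(1-Z^\tau)\tilde Y\|\lesssim KN^{-10}$. Since $\|X_l^*Z^\tau\|=\|Z^\tau X_l\|\le L$, we get $\|X_l^*\tilde Y\|\le L\|\tilde Y\|+O(1)$.

For the other product, let $\|g\|=1$. Then
\[
f:=\tilde Y^*g=\sum_Jf_J,\qquad f_J=P_J\Pi_Jg_J,\qquad\|g_J\|\lesssim1,
\]
where $J$ runs over levels in $(k',k'']$. For $x\in Q$ let $\sigma_i(x)$ be the largest element of $\Lambda_Q\cup\{-\infty\}$ that does not exceed $\tau_i(x)$. The map $\tau\mapsto S_{\tau,l}f_J$ is locally constant outside the $5\cdot2^{-l}$-neighborhood of $J$, and it vanishes to the left of that neighborhood. So $X_l^\tau f_J=X_l^\sigma f_J$ on $Q$ if $J$ is present. If $J$ is absent and has level $k$, then $Q\subset\hat F_J^c$, and \eqref{pointwise} gives $\sup_\tau|S_{\tau,l}f_J|^2\lesssim\cE_k(\Pi_Jg_J)$. By \eqref{loc2} and the triangle inequality,
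\[
\|X_lf-1_{G'}X_l^\sigma f\|\lesssim N\cdot m^{1/2}N^{-10}\le1 .
\]
Finally $X_l^\sigma=Z^\sigma X_l^\sigma$ has norm at most $L$. Hence $\|X_l\tilde Y^*\|\le L\|\tilde Y\|+O(1)$, and \eqref{cross} is proved.

\medskip\noindent\textbf{Step 3: bisection.}
Let $X=X_{k'}-X_k$ and $Y=X_{k''}-X_{k'}$, where $k<k'<k''$, and let $B=\max(\|X\|,\|Y\|)$. The operator $XX^*+YY^*$ has the same norm as the block matrix $\left(\begin{smallmatrix}X^*X&X^*Y\\Y^*X&Y^*Y\end{smallmatrix}\right)$. So \eqref{cross} gives
\[
\|X+Y\|^2\le B^2+\|X^*Y\|+2\|XY^*\|\le B^2+CL(B+1)\le(B+CL)^2 .
\]
Joining two adjacent ranges of levels thus adds at most $CL$ to the larger of their norms. Single levels have norm $O(1)$, and any range is assembled from them in $O(\log K)$ rounds.
\end{proof}

\section{Maximal estimates for spherical sums}\label{final}
We apply Proposition \ref{bisection} twice. The first application is on the line, and its conclusion bounds $L(1,M)$ for the second. The use of a binary decomposition on a finite set of frequencies follows Rademacher and Menshov, and Bourgain \cite{Bo}.

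\subsection{Partial sums with a bounded number of jumps}
With $m^\varepsilon$ in place of the logarithms, the next lemma follows from the variation norm Carleson theorem \cite{OSTTW}.

\begin{lem}\label{oneD}
In setting (I), let $m\le N$ and $0\le k\le K$, and let $\tau$ range over an interval of length $300$. Then
\[
\|\Var_m(\tau\mapsto S_{\tau,k}f)\|\lesssim\log K\,\log(mK)\,\|f\|.
\]
\end{lem}

\begin{proof}
We first show that $L(m,M)\lesssim\log(2M)$. Let $R=2^l$. The increments of length at most $1/R$ have square sum at most $R^{-1}\int|\partial_\tau S_{\tau,l}f|^2d\tau$. The integral of this in $x$ is $O(\|f\|^2)$ by Plancherel. Fix $Q\in\cQ_l$, and let $\lambda_1<\lambda_2<\cdots$ be the endpoints of the intervals forming $\Lambda_Q$. Every other increment kept by $Z^\sigma$ contains some $\lambda_j$. To bound these increments on $Q$, split $f=f'+f''$ with $f'=f1_{3Q}$.

Away from $t=0$, the kernel of $S_{\tau,l}$ is a constant times $e^{i\tau t}\widehat{\Phi'}(t/R)/t$. By \eqref{sobolev} and Plancherel in $\tau$, we have $\Var_m(S_{\tau,l}f''(x))^2\lesssim(|f|^2*\omega_l)(x)$ for $x\in Q$. This is acceptable after integrating and summing over $Q$.

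For $f'$, write $S_{\tau,l}=\int1_{\{A<\tau-s/R\}}\Phi'(s)\,ds$. By Minkowski's inequality and modulation, we may replace $S_{\tau,l}$ by the sharp cutoff $1_{\{A<\tau\}}$. The points $\lambda_j$ divide the frequency line into at most $2M+1$ gaps. Cut each increment at the first and last $\lambda_j$ that it contains. Each of the two outer pieces lies in a gap and shares an endpoint with it, and each gap contains at most two nontrivial outer pieces. The Carleson--Hunt inequality \cite{Ca,Hu},
\[
\big\|\sup_\tau|1_{\{A<\tau\}}g|\big\|\lesssim\|g\|,
\]
applied to the projection of $f'$ onto each gap, bounds the total contribution of the outer pieces by $O(\|f'\|^2)$. Each middle piece is a union of $O(\log 2M)$ dyadic blocks of gaps, and different middle pieces use different blocks. Each gap lies in $O(\log 2M)$ dyadic blocks. So Cauchy--Schwarz and Plancherel bound the middle pieces by $O(\log^2(2M)\|f'\|^2)$. Summing over $Q$ proves $L(m,M)\lesssim\log(2M)$.

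By modulation we may take $\tau\in[100,400]$. Linearize $\Var_m$ by measurable functions $\tau_i$ on $G=G'=\RR$. In this setting $\cE_ku=|u|^2*\omega_k$. For $J$ of level $k$ let
\[
H_J=\{1_{F_J}*\omega_k>K^{-4}\},\qquad\Pi_J=1_{H_J},\qquad\hat F_J=N_{K^32^k}(H_J).
\]
Then \eqref{loc1} follows from Fubini's theorem and \eqref{loc2} from \eqref{tail}. If $\hat F_J$ meets an interval $Q$ of length at most $2^k$, then $|F_J\cap N_{2K^32^k}(Q)|\gtrsim K^{-4}2^k$. At each level the sets $F_J$ overlap at most $3m$ times, so this happens for $O(mK^7)$ intervals per level. Proposition \ref{bisection} applies with $M=O(mK^8)$.
\end{proof}

\subsection{Spherical sums with few radii}
\begin{lem}\label{few}
In setting (II), if $M\le K^C$ then $L(1,M)\lesssim\log^3K$.
\end{lem}

\begin{proof}
Let $R=2^l$ and $S_\tau=S_{\tau,l}$. For $Q\in\cQ_l$, let $\lambda_0=80$ and let $\lambda_1\le\lambda_2\le\cdots$ be the left endpoints of the intervals forming $\Lambda_Q$. If $\tau\in\Lambda_Q$, then
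\[
|S_\tau f|\le|S_{80}f|+\Big(R^{-1}\int|\partial_\tau S_\tau f|^2d\tau\Big)^{1/2}+\max_j|(S_{\lambda_j}-S_{\lambda_0})f| .
\]
The first two terms have norm $O(\|f\|)$. For the third we may assume that $f$ has spectrum in $[79,421]$. Write $S_I=S_{\lambda'}-S_\lambda$ for $I=(\lambda,\lambda']$. A binary decomposition of $j$ gives
\[
\max_j|(S_{\lambda_j}-S_{\lambda_0})f|^2\lesssim\log K\sum_{\nu\le C\log K}\ \sum_{I\in\mathcal F_{Q,\nu}}|S_If|^2,
\]
where each $\mathcal F_{Q,\nu}$ consists of at most $M$ consecutive intervals.

Partition frequency space into cones $\theta$ of aperture $\sim c_0R^{-1/2}$, and write $f=\sum f_\theta$. Choose Schwartz functions $\varphi_Q$ with $|\varphi_Q|\ge1$ on $Q$, with Fourier support in $B(0,R^{-1/2})$, and with $\sum_Q|\varphi_Q|^2\lesssim1$. As $\theta$ varies, the Fourier supports of the functions $\varphi_QS_If_\theta$ have bounded overlap. Hence for each $\nu$,
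\begin{equation}\label{localorth}
\sum_Q\sum_{I\in\mathcal F_{Q,\nu}}\int_Q|S_If|^2\lesssim\sum_\theta\sum_Q\int|\varphi_Q|^2\sum_{I\in\mathcal F_{Q,\nu}}|S_If_\theta|^2\lesssim\sum_\theta\|\Var_{M+1}(S_\tau f_\theta)\|^2,
\end{equation}
where $\tau$ ranges over $[80,420]$.

Rotate so that $\theta$ contains the positive $\xi_1$-axis. On the support of $\hat f_\theta$ we have $|\xi|^2=\xi_1^2+O(1/R)$. There the symbol
\[
\eta_\tau(\xi)=\Phi\big(R(\tau-|\xi|^2/2)\big)-\Phi\big(R(\sqrt{2\tau}-\xi_1)\big)
\]
vanishes unless $|\tau-|\xi|^2/2|\lesssim1/R$, and it satisfies $|\eta_\tau|+R^{-1}|\partial_\tau\eta_\tau|\lesssim1$. By \eqref{sobolev} and Plancherel, it contributes $O(\|f_\theta\|)$ to the norm of the variation. The remaining symbol $\Phi(R(\sqrt{2\tau}-\xi_1))$ contributes $O(\log^2K\,\|f_\theta\|)$, by Lemma \ref{oneD} in the variable $x_1$. So \eqref{localorth} is $O(\log^4K\,\|f\|^2)$, and the third term has squared norm $O(\log^6K\,\|f\|^2)$.
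\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{annulus}]
We first construct a localizer in setting (II) for a set $F$ of finite measure at level $k$. Put $R=K^32^k$ and $h=1/R$. Dilating space and time by $h$ turns $U(t)$ into $\cU_{ht+ih}$. By \eqref{tail}, in the new variables
\[
\cE_ku\lesssim K^3\int_{-1}^1|\cU_{t+ih}u|^2dt
\]
up to a function with integral $O(N^{-20}\|u\|^2)$. Apply Theorem \ref{waves} to the dilate of $F$, and set
\[
\Pi u=\int_{|v|\le50,\ \ell_{a,v}\subset F^*}\langle u,\phi_{a,v}\rangle\phi_{a,v}\,d\mu,\qquad\hat F=N_r(F^*).
\]
The packets with $|v|>50$ make up a Fourier multiplier, which is $O(e^{-c_0/h})$ on functions with spectrum in $[0,800]$. The rest of $1-\Pi$ is covered by \eqref{wavesineq}. This proves \eqref{loc1}. By \eqref{packet} with $s=h$ and $Y=0$,
\[
|\cU_{t+ih}\phi_{a,v}(x)|\lesssim h^{-n/4}e^{-c_0|x-a-tv|^2/h}.
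\]
For the packets in $\Pi$ and for $x\notin\hat F$, we have $|x-a-tv|\ge Kh^{1/2}$ when $|t|\le1$. Schur's test gives $\|1_{\hat F^c}\cU_{t+ih}\Pi\|\lesssim h^{-C}e^{-c_0K^2}$, which proves \eqref{loc2}. Since $Rr\ge\sqrt n\,2^{k/2}$, in the original variables we have
\begin{equation}\label{hull}
|N_{\sqrt n2^{k/2}}(\hat F)|\le K^C|F|.
\end{equation}

Now let $G$ be a set of finite measure on which $\sup_\tau|S_{\tau,K}f|>\lambda$. Choose a measurable $\tau=\tau_1$ on $G$ with $|S_{\tau(x),K}f(x)|>\lambda$. Give each $F_J$ the localizer above, and let $\mathcal N$ be the sum over all $J$ of the indicators of the neighborhoods in \eqref{hull}. Then $\int\mathcal N\le3K^{C+1}|G|$. Put $M=K^{C+2}$ and $G'=\{x\in G:\mathcal N(x)\le M\}$, so that $|G'|\ge|G|/2$.

If $Q\in\cQ_l$ contains a point $x\in G'$ and meets $\hat F_J$, with $J$ of level greater than $l$, then $J$ is counted by $\mathcal N(x)$. So Proposition \ref{bisection} applies with $m=1$. With Lemma \ref{few} it gives
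\[
\lambda^2|G|/2\le\|1_{G'}X_K^\tau f\|^2\lesssim(\log K)^8\|f\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $R\le1$ we have $|S_Rf|\lesssim\|f\|$. Let $\beta$ be smooth, equal to $1$ for $|\xi|\le1/2$, and supported in $|\xi|\le1$. For $j\ge0$ put $\hat f_j=(1-\beta(2^{-j}\xi))1_{\{|\xi|\le2^{j+1}\}}\hat f$. If $2^j\le R<2^{j+1}$, then $S_Rf-S_Rf_j$ has Fourier transform $\beta(2^{-j}\xi)\hat f$, so it is dominated by the Hardy--Littlewood maximal function of $f$.

Let $K_j=nj+K_0$ with $K_0$ large. Then $\sum_j(\log K_j)^8\|f_j\|^2$ is at most a constant times the weighted sum or integral in the theorem. It therefore suffices to prove
\begin{equation}\label{dyadicpiece}
\Big\|\sup_{2^j\le R<2^{j+1}}|S_Rf_j|\Big\|_{L^{2,\infty}}\lesssim(\log K_j)^4\|f_j\|
\end{equation}
on a unit ball or on $\TT^n$. After a dilation, Theorem \ref{annulus} gives this bound on $\RR^n$ for the smooth symbols
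\[
\Phi\big(100\cdot2^{K_j}4^{-j}(R^2-|\xi|^2)\big).
\]
Each of them differs from the sharp cutoff on a set of measure $O(1)$. By Cauchy--Schwarz the two operators applied to $f_j$ differ pointwise by $O(\|f_j\|)$. This proves \eqref{dyadicpiece} on a unit ball.

On $\TT^n$ we may take $R^2\in\ZZ+\frac12$. The smooth symbols are then constant near each lattice point and agree there with the sharp cutoffs. Let $\varphi$ be a Schwartz function with compact Fourier support and $|\varphi|\ge1$ on the unit ball. For large $T$ the smooth operators send $f_j(x)\varphi(x/T)$ to $S_Rf_j(x)\varphi(x/T)$. Apply the Euclidean bound to this function, divide by $T^{n/2}$, and let $T\to\infty$ to obtain \eqref{dyadicpiece}.

Finally, functions with compactly supported Fourier transform are dense in the weighted space, and for them $S_Rf=f$ when $R$ is large. Almost everywhere convergence follows from the maximal inequality.
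\end{proof}

\end{document}
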